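\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Pin}{Pin}

\begin{document}

\title{Monopole lines and the bulk transition of $SO(N)$ lattice gauge theory in 4D}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
We study Wilson's lattice gauge theory in four dimensions with gauge group $SO(N)$, for $N$ even. Simulations show a ``bulk'' phase transition between strong and weak coupling. We prove that there is a transition for every even $N$, including the simple groups $SO(6), SO(8), \ldots$

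Each inverse coupling $\beta$ lies in either a {\em trivial phase} (where the free energy of a torus is extensive up to an exponentially small error) or a {\em nontrivial phase} (where the error stays bounded away from zero). The nontrivial phase is closed, omits $0$, and contains all large $\beta$. Zeros of the periodic partition functions accumulate at its smallest point $\beta_c$, and the plaquette correlation length on tori is unbounded near $\beta_c$.

The proof adapts the vortex line argument that Sheffield and Yadin devised for tricolor percolation: we find a locally invisible boundary condition that forces a long monopole line. The order of the transition, and the case of odd $N$, are left open.
\end{abstract}

\section{Introduction}

\subsection{Overview of the model}

Four-dimensional lattice gauge theory with the abelian group $U(1)=SO(2)$ is known to have two phases. At strong coupling it has a mass gap and confines charges \cite{OS}. At weak coupling it does neither, by theorems of Guth \cite{Guth} and Fr\"ohlich and Spencer \cite{FS}. Their proofs use Fourier duality to rewrite the model as a gas of magnetic monopole lines, and they rely on the group being abelian.

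This paper concerns the group $G=SO(N)$, where $N\geq 2$ is even throughout. A {\em shape} is a vector $\M=(M_1,\ldots,M_4)$ of even integers, each at least $4$. It determines a discrete torus $\T_\M=\prod_i \Z/M_i\Z$ with $|\M|=\prod_i M_i$ vertices. We call the unit faces of dimensions two, three and four {\em plaquettes}, {\em cubes} and {\em cells}. The plaquette with base point $x$ and directions $i<j$ is written $(x;i,j)$, and similarly for cubes. The distance between two plaquettes is the $\ell^\infty$ distance between their base points.

A configuration assigns a matrix $U_{xy}=U_{yx}^{-1}\in G$ to each oriented edge. For $p=(x;i,j)$, let $U_p$ be the product of these matrices around $p$, starting from $x$ in direction $i$. Put $S(g)=N-\Tr g$. Wilson's model \cite{Wilson} at inverse coupling $\beta\geq 0$ is the probability measure
$$ \frac{1}{Z(\M)}\exp\Bigl(-\beta\sum_p S(U_p)\Bigr)\,dU, $$
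where $dU$ is the product of the Haar probability measures. The letter $L$ always denotes an even integer, at least $4$, and we write $\T_L$ and $Z_L$ when all four sides equal $L$. See \cite{ChYM} for an introduction aimed at probabilists.

Physicists have long observed that many such models undergo a {\em bulk transition} at a finite value of $\beta$. For $SO(3)$ this goes back to Greensite and Lautrup \cite{GL} and to Halliday and Schwimmer \cite{HS}, who attributed it to $\Z_2$ monopoles. Bursa, Lau and Teper \cite{BLT} report a strong first-order transition for a range of groups $SO(N)$, including $N=4,6,8$ and $16$. In contrast, the simulations for $SU(2)$ and $SU(3)$ show only a crossover, so one should not expect a proof that applies to every group.

Much less has been proved for non-abelian Lie groups. Borgs and Seiler \cite{BS} established a deconfinement transition at positive temperature, that is, when one side of the torus stays bounded. The closest result to ours is due to van Enter and Shlosman \cite{vES}. They obtained a first-order bulk transition after replacing Wilson's action by a high power of it, which makes the model resemble a Potts model with many states. Their method does not reach Wilson's action. We know of no earlier proof of a bulk transition on the four-dimensional cubic lattice for Wilson's action in the defining representation of a simple Lie group.

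\subsection{New results} \label{sec:results}

We will see in Section \ref{sec:dichotomy} that the limit $f=\lim_{L\to\infty} L^{-4}\log Z_L$ exists, and that
$$ D_L=D_L(\beta):=\log Z_L-L^4 f $$
is non-negative. One can think of $e^{D_L}$ as the effective number of vacuum states on the torus. In lattice models with convergent contour expansions, it tends to the number of coexisting phases \cite{BK}.

\begin{dfn}
We say that $\beta$ is in the {\em trivial phase} if $D_L(\beta)$ decays exponentially in $L$, and in the {\em nontrivial phase} if $\inf_L D_L(\beta)>0$.
\end{dfn}

There is no third possibility, because of the following finite-size criterion.

\begin{thm} \label{thm:dichotomy}
Let $\alpha=2^{-20}$. If $D_{L_0}(\beta)<\alpha$ for some $L_0$, then $D_L(\beta)\leq 2^{-L/(2L_0)}$ for all $L\geq L_0$. Consequently, the two phases partition $[0,\infty)$, and the trivial phase is relatively open and contains $0$.
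\end{thm}

The doubling argument behind Theorem \ref{thm:dichotomy} is not ours. It comes from the recent proof of the Haldane gap, and Grover \cite{Grover} extended it to higher dimensions. We include a short proof of the version we need. It also shows that the trivial phase is massive.

\begin{thm} \label{thm:decay}
If $\beta$ is in the trivial phase, then there are $C,c>0$ such that
$$ |\Cov(\Tr U_p,\Tr U_q)|\leq Ce^{-c\,\dist(p,q)} $$
for all $L$, all tori with sides in $\{L,2L\}$, and all plaquettes $p,q$.
\end{thm}

Our main result is that the trivial phase does not extend to weak coupling.

\begin{thm} \label{thm:main}
For every even $N$ there is $\beta_1<\infty$ such that the nontrivial phase contains $[\beta_1,\infty)$. In fact $\liminf_{L\to\infty} D_L(\beta)\geq 1/8$ for all $\beta\geq\beta_1$.
\end{thm}

The nontrivial phase is thus closed and non-empty, and it has a smallest element $\beta_c\in(0,\beta_1]$. The next theorem says that $\beta_c$ is a transition point in two familiar senses. Both refer to ordinary periodic boundary conditions, and the first is the criterion of Yang and Lee \cite{YL} and Fisher \cite{Fisher}.

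\begin{thm} \label{thm:transition}
Fix $\delta\in(0,\beta_c)$. The following hold for all sufficiently large $L$.
\begin{enumerate}
\item At least one of the entire functions $\beta\mapsto Z_L$ and $\beta\mapsto Z_{2L}$ has a complex zero within distance $\delta$ of $\beta_c$.
\item There are $\beta\in(\beta_c-\delta,\beta_c)$, a torus with sides in $\{L,2L\}$, and plaquettes $p,q$ with $\dist(p,q)\geq L/2-2$, such that
$$ \Cov(\Tr U_p,\Tr U_q)\geq c\,\delta^{-2}L^{-8}. $$
Here $c>0$ is an absolute constant.
\end{enumerate}
\end{thm}

In particular, the constants in Theorem \ref{thm:decay} cannot be chosen uniformly as $\beta\uparrow\beta_c$.

We can also say something about each individual large $\beta$. A {\em boundary condition} for a box prescribes the matrices on the edges that lie in its boundary.

\begin{thm} \label{thm:boundary}
Let $\beta\geq\beta_1$. For every large $r$ there are an event $A_r$, determined by the traces of the plaquettes in $[-r,r]^4$, and two boundary conditions for $[-2r,2r]^4$ under which the probabilities of $A_r$ differ by at least $2^{-13}$.
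\end{thm}

So weak spatial mixing, measured in total variation, fails throughout the weak coupling regime. This is of some interest because decay of correlations under arbitrary boundary conditions is the hypothesis of Chatterjee's criterion for confinement \cite{ChConf}.

The proofs use only that $S$ is continuous and non-negative, vanishes only at the identity, and is invariant under inversion and under conjugation by $O(N)$. All five theorems therefore hold for any such plaquette action, with $S(U_p)$ in place of $\Tr U_p$. Changing the action within this class can move the transition but cannot remove it.

\subsection{Open problems}

The argument does not locate $\beta_c$ or determine the order of the transition. It does not show that the infinite-volume function $f$ is singular there.

\begin{ques} Is $f$ non-differentiable at $\beta_c$, as the simulations suggest? \end{ques}

\begin{ques} Is the nontrivial phase equal to $[\beta_c,\infty)$? \end{ques}

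Theorem \ref{thm:main} is compatible with a mass gap at weak coupling. For $N\geq4$ one expects a gap above several nearly degenerate vacua, which differ in their magnetic flux.

\begin{ques} For $N\geq 4$ and large $\beta$, does $e^{D_L}$ converge to an integer? \end{ques}

We make essential use of the central element $-I$, which does not belong to $SO(N)$ when $N$ is odd.

\begin{ques} Is the nontrivial phase non-empty for $SO(3)$? \end{ques}

\subsection{Monopole line interpretation}

The group $O(N)$ has a double cover $\Pin(N)$, with kernel $\{\pm1\}$; the appendix collects the facts about it that we use. Lift each edge variable to this cover arbitrarily, and let $\tilde U_p$ be the product of the lifts around $p$. Set $\sigma_p=1$ if $\tilde U_p$ is nearer to $1$ than to $-1$, and $\sigma_p=-1$ otherwise. A cube is a {\em $\Z_2$ monopole} \cite{HS,MP} if the product of $\sigma_p$ over its six faces is $-1$. Each cube lies in two cells, and each cell contains an even number of monopoles. The monopoles therefore form closed lines in the dual lattice. They are costly when $\beta$ is large, since every monopole has a face on which $U_p$ is far from the identity.

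Our plan comes from the work of Sheffield and Yadin \cite{SY} on the vortex lines of tricolor percolation. They prove a finite-size criterion, which makes the phase of short lines open. They then build a prism in which the model is locally almost homogeneous, but through which one unit of flux must pass. The flux forces a long line, and so the phase of short lines cannot be everything.

Here the role of the prism is played by a twisted torus. The twist is invisible in any box, yet it forces a monopole line to wind around the torus (Proposition \ref{prop:forced}). At large $\beta$ a Peierls estimate shows that this line makes the twisted partition function exponentially smaller than $Z_L$ (Proposition \ref{prop:peierls}). In the trivial phase, on the other hand, the two partition functions are asymptotically equal (Proposition \ref{prop:compare}). Four dimensions are needed because in three dimensions a monopole is a point, and forcing one has a bounded cost.

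The twist combines 't Hooft's boundary conditions \cite{tH} with the $C$-periodic ones of Kronfeld and Wiese \cite{KW}. Such combinations have been used to create monopoles in simulations of Higgs models \cite{DKRS,EMRS}. The underlying obstruction is known in physics as a mixed anomaly of $SO(N)$ gauge theory; see \cite{HL} and, for a variant, \cite[Example 4.19]{Lectures}. What is new here is the rigorous passage from this obstruction to a phase transition of Wilson's model.

\section{Proofs}

\subsection{Proof of Theorems \ref{thm:dichotomy} and \ref{thm:decay}} \label{sec:dichotomy}

Fix a direction $i$ and the three sides $\M'$ transverse to it, and write $(T,\M')$ for the shape whose $i$th side is $T$. {\em Slice} $t$ is the three-dimensional torus $\{x_i=t\}$. {\em Layer} $t$ consists of slices $t$ and $t+1$ and the edges between them. Let $H_t$ be the sum of $S(U_p)$ over the plaquettes that join these two slices, plus half the sum over the plaquettes that lie in one of them. Then $\sum_t H_t=\sum_p S(U_p)$.

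Given configurations $u,v$ on the two slices, let $K(u,v)$ be the integral of $e^{-\beta H_t}$ over the edges between them. This kernel is continuous, symmetric and strictly positive. It defines a self-adjoint Hilbert--Schmidt operator, the {\em transfer operator}. By the Perron--Frobenius--Jentzsch theorem its eigenvalues satisfy $\lambda_0>|\lambda_1|\geq|\lambda_2|\geq\cdots$, and $\lambda_0$ has a positive unit eigenfunction $\psi_0$. We have
\begin{equation} \label{eq:trace}
Z(T,\M')=\Tr K^T=\sum_j\lambda_j^T ,
\end{equation}
and all the terms are non-negative because $T$ is even.

Write $h(\M)=|\M|^{-1}\log Z(\M)$. By \eqref{eq:trace}, $Z(T,\M')^{1/T}$ decreases to $\lambda_0$ as $T\to\infty$. Thus $h$ is non-increasing in each side. It is bounded below by $-12N\beta$, so the limit $f$ exists and equals $\inf h$. Put $D(\M)=|\M|(h(\M)-f)\geq0$. For $\M=(T,\M')$ we obtain
\begin{equation} \label{eq:excited}
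\lambda_0^T\geq e^{|\M|f}, \qquad \sum_{j\geq1}(\lambda_j/\lambda_0)^T\leq e^{D(\M)}-1 .
\end{equation}
Monotonicity of $h$ also gives
\begin{equation} \label{eq:mono}
D(\M)\leq |\M|L^{-4}D_L \quad\text{whenever all sides of $\M$ are at least $L$.}
\end{equation}
Each $h(\M)$ is $12N$-Lipschitz in $\beta$, so $f$ and $D_L$ are continuous in $\beta$.

It is convenient to have a version of $D_L$ that involves only finite tori. For $0\leq i\leq 4$, let $\mathbf L^i$ be the shape whose first $i$ sides are $2L$ and whose other sides are $L$. Define
$$ \Delta_L=\log Z_L-\tfrac1{16}\log Z_{2L}, \qquad P_i(L)=\frac{Z(\mathbf L^i)}{Z(\mathbf L^{i-1})^2}\quad(1\leq i\leq4). $$
By \eqref{eq:trace} we have $0<P_i(L)\leq1$, and a telescoping sum shows that
\begin{equation} \label{eq:telescope}
\Delta_L=\sum_{i=1}^4 2^{-i}\bigl(-\log P_i(L)\bigr).
\end{equation}

\begin{lem} \label{lem:Delta}
We have $\Delta_L\leq D_L\leq16\Delta_L$.
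\end{lem}

\begin{proof}
The first inequality holds because $\Delta_L=D_L-D_{2L}/16$. For the second, put $\phi(\M)=L^{-4}\log Z_L-h(\M)$, which is non-negative on shapes with all sides at least $L$. Fix a direction, and transverse sides $\M'$ that are at least $L$. By \eqref{eq:trace}, $Z(2L,\M')\leq\lambda_0^LZ(L,\M')$. Hence for every $T$,
$$ h(T,\M')\geq\frac{\log\lambda_0}{|\M'|}\geq 2h(2L,\M')-h(L,\M'), $$
where $|\M'|$ is the product of the transverse sides. It follows that $\phi(T,\M')\leq2\phi(2L,\M')$. Applying this in each direction in turn gives $\phi(T,T,T,T)\leq16\,\phi(2L,2L,2L,2L)$ for $T\geq L$. Let $T\to\infty$ and multiply by $L^4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dichotomy}]
Suppose that $D_L\leq1/64$. For each $i$ we can write $P_i(2L)=Z(4L,\M')/Z(2L,\M')^2$, where the sides of $\M'$ belong to $\{2L,4L\}$. By \eqref{eq:mono}, $D(L,\M')\leq64D_L\leq1$. Using $Z(4L,\M')\geq\lambda_0^{4L}$ and then \eqref{eq:excited},
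$$ -\log P_i(2L)\leq2\sum_{j\geq1}(\lambda_j/\lambda_0)^{2L}\leq2\Bigl(\sum_{j\geq1}(\lambda_j/\lambda_0)^{L}\Bigr)^2\leq2\,(128D_L)^2 . $$
Lemma \ref{lem:Delta} and \eqref{eq:telescope} now give $D_{2L}\leq2^{19}D_L^2$.

If $D_{L_0}<\alpha$, then by induction $2^{19}D_{2^kL_0}\leq2^{-2^k}$ for all $k\geq0$. For $2^kL_0\leq L<2^{k+1}L_0$, we deduce from \eqref{eq:mono} that $D_L\leq16D_{2^kL_0}\leq2^{-L/(2L_0)}$.

So either $D_L\geq\alpha$ for every $L$, or $\beta$ is in the trivial phase. The trivial phase is the union of the open sets $\{\beta: D_{L_0}(\beta)<\alpha\}$. It contains $0$ because $D_L(0)=0$.
\end{proof}

Note that this proof makes the decay of $D_L$ uniform on compact subsets of the trivial phase.

\begin{proof}[Proof of Theorem \ref{thm:decay}]
We may assume that $L$ is large and that $n=\dist(p,q)\geq1$. Use the transfer operator in a direction in which this distance is attained, and let $T$ be the corresponding side, so that $n\leq T/2$. Rescale $K$ so that $\lambda_0=1$. Let $T'$ be the largest even integer not exceeding $T/2-1$. Applying \eqref{eq:excited} and \eqref{eq:mono} to the shape $(T',\M')$ gives $\sum_{j\geq1}|\lambda_j|^{T'}\leq Ce^{-cT'}$. Thus $|\lambda_1|\leq e^{-c/2}$. Moreover, for $t\geq T'$ the operator $K^t$ is within $Ce^{-cT'}$, in trace norm, of the projection onto $\psi_0$.

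Inserting the factor $\Tr U_p$ in the integral that defines $K$ gives a kernel $A_p$ with $|A_p(u,v)|\leq NK(u,v)$. Hence $\|A_p\|\leq N$, and likewise for $q$. After exchanging $p$ and $q$ if necessary,
$$ \E[\Tr U_p\Tr U_q]=\frac{\Tr(A_pK^{n-1}A_qK^{T-n-1})}{\Tr K^T}=\langle\psi_0,A_pK^{n-1}A_q\psi_0\rangle+O(e^{-cT'}). $$
In the same way $\E[\Tr U_p]=\langle\psi_0,A_p\psi_0\rangle+O(e^{-cT'})$. The covariance is therefore at most $N^2|\lambda_1|^{n-1}+O(e^{-cT'})$ in absolute value.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Let $\kappa=\mathrm{diag}(-1,1,\ldots,1)$, an element of $O(N)\setminus G$. The {\em twisted model} on $\T_L$ differs from the ordinary one in two ways.
\begin{itemize}
\item The edges $(x,x+e_3)$ with $x_3=0$ form the {\em seam}. On these edges the variable is $V\kappa$, where $V$ is integrated over $G$ with Haar measure. Every plaquette has zero or two seam edges, so $U_p$ still belongs to $G$.
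\item The plaquettes $(x;1,2)$ with $x_1=x_2=0$ are {\em flipped}. We put $\hat U_p=-U_p$ if $p$ is flipped, and $\hat U_p=U_p$ otherwise. Since $N$ is even, $\hat U_p\in G$.
\end{itemize}
The twisted partition function is
$$ \hat Z_L=\int\exp\Bigl(-\beta\sum_pS(\hat U_p)\Bigr)\,dU . $$
We write $\hat Z_L[A]$ and $Z_L[A]$ for the integrals restricted to an event $A$. Let $\eps_0>0$ be the constant of Lemma \ref{lem:small}. A cell is {\em bad} if it contains a plaquette with $S(\hat U_p)>\eps_0$, or with $S(U_p)>\eps_0$ in the ordinary model. A {\em bad path} of length $k$ is a sequence of $k$ distinct bad cells, each sharing a cube with the next.

We first check that the twist cannot be detected locally.

\begin{lem} \label{lem:local}
Let $\Lambda\subset\T_L$ be a box with sides less than $L-1$. There is a measure-preserving change of variables $U\mapsto U'$, acting on each edge of $\Lambda$ separately, such that $U'$ takes values in $G$ and $S(\hat U_p)=S(U'_p)$ for all $p\subset\Lambda$.
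\end{lem}

\begin{proof}
Identify $\Lambda$ with a box in $\Z^4$, in such a way that any seam edges in it are based at $x_3=0$ and any flipped plaquettes are based at $x_1=x_2=0$. If $\Lambda$ contains seam edges, put $\theta_x=\kappa$ for $x_3>0$ and $\theta_x=I$ otherwise, and replace $U_{xy}$ by $\theta_xU_{xy}\theta_y^{-1}$. This brings every variable into $G$ and conjugates each $U_p$. If $\Lambda$ contains flipped plaquettes, then multiply by $-I$ the variables on the edges $(x,x+e_1)$ with $x_1=0$ and $x_2\leq0$. The flipped plaquettes contain exactly one such edge, and all others contain zero or two.
\end{proof}

Globally, however, the twist carries one unit of monopole flux in the fourth direction.

\begin{prop} \label{prop:forced}
Every configuration of the twisted model contains a bad path of length $L$.
\end{prop}

\begin{proof}
We use the notation of the appendix. Choose lifts $\tilde U_{xy}=\tilde U_{yx}^{-1}\in\Pin(N)$ of the edge variables. For each $p$, let $s_p$ be a lift of $\hat U_p$ that is as near as possible to $1$. Since $\Gamma$ is a lift of $-I$, there are signs $\sigma_p$ such that
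$$ \tilde U_p=\begin{cases}\sigma_p\Gamma s_p&\text{if $p$ is flipped,}\\ \sigma_ps_p&\text{otherwise.}\end{cases} $$

Substitute this into the identity \eqref{eq:bianchi} for a cube $\omega=(x;i,j,k)$. Let $m(\omega)$ be the left side of \eqref{eq:bianchi} with each $\tilde U_p$ replaced by $s_p$. Its six factors lie over $G$, so they commute with $\Gamma$ by \eqref{eq:Gamma}. The cube has a flipped face only if $(i,j)=(1,2)$ and $x_1=x_2=0$. In that case it has two, namely the first and fourth factors in \eqref{eq:bianchi}, and they contribute
$$ \Gamma\,u_k\Gamma^{-1}u_k^{-1}=\det\pi(u_k). $$
This equals $-1$ exactly when the edge $(x,x+e_k)$ belongs to the seam. We conclude that
\begin{equation} \label{eq:charge}
m(\omega)=\chi(\omega)\prod_{p\subset\omega}\sigma_p\in\{\pm1\},
\end{equation}
where $\chi(\omega)=-1$ for the cubes $((0,0,0,x_4);1,2,3)$, and $\chi(\omega)=1$ for all other cubes. Call $\omega$ a monopole if $m(\omega)=-1$. By Lemma \ref{lem:small}, both cells that contain a monopole are bad.

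Take the product of \eqref{eq:charge} over the eight cubes of a cell. Each plaquette of the cell occurs twice, and the number of cubes with $\chi=-1$ is zero or two. So the product is $1$. Regard the cells as vertices of the dual lattice and the cubes as its edges. The monopoles then form a subgraph with all degrees even, which is an edge-disjoint union of simple cycles.

Now take the product of \eqref{eq:charge} over all cubes in the slice $\{x_4=0\}$. Again each plaquette occurs twice, but this time exactly one cube has $\chi=-1$. The slice therefore contains an odd number of monopoles, and one of the cycles crosses it an odd number of times. That cycle winds around the torus in the fourth direction, so it visits at least $L$ cells.
\end{proof}

The next proposition is the Peierls estimate. It is important that the right side involves the ordinary partition function in both cases.

\begin{prop} \label{prop:peierls}
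There is a constant $C=C(N)$ such that the following holds with $\eta=Ce^{-\beta\eps_0/8}$. If $A$ is the event that $k$ given distinct cells are all bad, then
$$ \hat Z_L[A]\leq\eta^kZ_L \qquad\text{and}\qquad Z_L[A]\leq\eta^kZ_L . $$
\end{prop}

\begin{proof}
Reducing coordinates modulo $2$ identifies each cell $Q$ with $Q_0=[0,1]^4$. Given a bounded measurable function $F\geq0$ of the edge variables of $Q_0$, let $F^Q$ be the corresponding function of the edge variables of $Q$, and put
$$ \|F\|=\Bigl(\int\prod_QF^Q\,dU\Bigr)^{1/L^4}. $$
The chessboard estimate \cite{FILS} states that for any family $(F_Q)$ of such functions,
\begin{equation} \label{eq:chess}
\int\prod_Q(F_Q)^Q\,dU\leq\prod_Q\|F_Q\| .
\end{equation}
To recall why, integrate out the edges in the first direction. The left side becomes $\Tr(A_0\cdots A_{L-1})$, with one kernel $A_t$ for each layer. H\"older's inequality for traces bounds this by $\prod_t(\Tr(A_tA_t^*)^{L/2})^{1/L}$. Each of these traces is an integral of the original form, with the functions of layer $t$ copied to all layers. Repeating the step in the other three directions gives \eqref{eq:chess}.

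Observe that $\|F\circ\tau\|=\|F\|$ whenever $\tau$ acts on each edge of $Q_0$ separately by a measure-preserving bijection. Indeed, we may apply to every edge of the torus the bijection attached to its image in $Q_0$.

Let $F=\exp(-\frac\beta4\sum_{p\subset Q_0}S(U_p))$, and let $F_*$ be $F$ times the indicator that $Q_0$ is bad. Each plaquette lies in four cells, so $\|F\|^{L^4}=Z_L$. The integrand of $Z_L[A]$ is a product over cells, in which $k$ cells carry $F_*$ and the others carry $F$. By Lemma \ref{lem:local}, the same is true of $\hat Z_L[A]$, except that each factor is composed with a map $\tau$ as above, depending on the cell. In both cases \eqref{eq:chess} gives the upper bound $(\|F_*\|/\|F\|)^kZ_L$.

Clearly $\|F_*\|\leq e^{-\beta\eps_0/4}$. Choose a symmetric neighborhood $W$ of $I$ in $G$ such that $S\leq\eps_0/48$ on products of four elements of $W$, and let $w>0$ be its Haar measure. There are four edges and six plaquettes per vertex. Restricting all edge variables to $W$ therefore gives $\|F\|\geq w^4e^{-\beta\eps_0/8}$, and we can take $C=w^{-4}$.
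\end{proof}

It remains to show that the twist costs almost nothing when $D_L$ is small. For this we view each half of the twist as a symmetry of a transfer operator.

\begin{lem} \label{lem:symmetry}
Let $K$ be a continuous, symmetric, strictly positive kernel on the space of slice configurations, with top eigenvalue $\lambda_0$. Let $R$ be a measure-preserving involution of this space with $K(Ru,Rv)=K(u,v)$, and let $\mathcal R\psi=\psi\circ R$. Then for even $T$,
$$ 2\lambda_0^T-\Tr K^T\leq\Tr(K^T\mathcal R)\leq\Tr K^T . $$
\end{lem}

\begin{proof}
The operator $\mathcal R$ is unitary, commutes with $K$ and preserves positivity. Since $\lambda_0$ is simple, $\mathcal R\psi_0=\psi_0$. In an orthonormal eigenbasis, $\Tr(K^T\mathcal R)=\lambda_0^T+\sum_{j\geq1}\lambda_j^T\langle\psi_j,\mathcal R\psi_j\rangle$, and each inner product lies in $[-1,1]$.
\end{proof}

\begin{prop} \label{prop:compare}
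For all $\beta$ and $L$, we have $(1-8D_L)Z_L\leq\hat Z_L\leq Z_L$.
\end{prop}

\begin{proof}
Let $Z^\kappa(\M)$ be the partition function of the model on $\T_\M$ that has the seam but no flipped plaquettes. Let $K$ be the ordinary transfer operator in the third direction, and let $R$ conjugate every variable in a slice by $\kappa$. Then $K(Ru,Rv)=K(u,v)$, and the layer that contains the seam has kernel $K(u,Rv)$. So $Z^\kappa(\M)=\Tr(K^{M_3}\mathcal R)$. Lemma \ref{lem:symmetry} and \eqref{eq:excited} give
$$ 2e^{|\M|f}-Z(\M)\leq Z^\kappa(\M)\leq Z(\M). $$
Write $Y_1=Z^\kappa(L,L,L,L)$ and $Y_2=Z^\kappa(2L,L,L,L)$. Since $Z(2L,L,L,L)\leq Z_L^2$, we find that
\begin{equation} \label{eq:Y}
Y_1\leq Z_L,\qquad Y_2\geq(2e^{-2D_L}-1)Z_L^2\geq(1-4D_L)Z_L^2 .
\end{equation}

Next let $K'$ be the transfer operator in the first direction for the model with the seam. It is defined just as before, except that the seam edges of a slice take values in $G\kappa$. Its kernel is again continuous, symmetric and strictly positive. We have $Y_1=\Tr(K')^L$ and $Y_2=\Tr(K')^{2L}$, so its top eigenvalue $\mu$ satisfies $\mu^L\geq Y_2/Y_1$. By \eqref{eq:Y}, $\mu^L\geq(1-4D_L)Z_L$.

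Let $R'$ multiply by $-I$ the variables on the edges $(x,x+e_2)$ of a slice that have $x_2=0$. Every plaquette within a slice has zero or two such edges, and $-I$ is central. Hence $K'(R'u,R'v)=K'(u,v)$. The flipped plaquettes are exactly the plaquettes of layer $0$ that join two such edges, so in the twisted model this layer has kernel $K'(u,R'v)$. Thus $\hat Z_L=\Tr((K')^L\mathcal R')$, and Lemma \ref{lem:symmetry} gives
$$ (1-8D_L)Z_L\leq2\mu^L-Y_1\leq\hat Z_L\leq Y_1\leq Z_L . \qedhere $$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose $\beta_1$ so that $\eta\leq1/16$ for all $\beta\geq\beta_1$. There are at most $L^48^L$ paths of $L$ cells in $\T_L$. By Propositions \ref{prop:forced} and \ref{prop:peierls},
\begin{equation} \label{eq:small}
\hat Z_L\leq L^4(8\eta)^LZ_L\leq L^42^{-L}Z_L .
\end{equation}
Proposition \ref{prop:compare} now gives $8D_L\geq1-L^42^{-L}$. So $\beta$ is not in the trivial phase, and by Theorem \ref{thm:dichotomy} it is in the nontrivial phase.
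\end{proof}

Proposition \ref{prop:compare} and \eqref{eq:small} also provide an order parameter.

\begin{cor}
As $L\to\infty$, the ratio $\hat Z_L/Z_L$ tends to $1$ if $\beta<\beta_c$ and to $0$ if $\beta\geq\beta_1$. In both cases the convergence is exponentially fast.
\end{cor}

\subsection{Proof of Theorem \ref{thm:transition}}

The interval $[0,\beta_c)$ lies in the trivial phase, and $\beta_c$ does not. By Theorem \ref{thm:dichotomy} and Lemma \ref{lem:Delta},
\begin{equation} \label{eq:critical}
\Delta_L(\beta_c)\geq\alpha/16=2^{-24}\quad\text{for all }L,
\end{equation}
whereas $\Delta_L$ decays exponentially, uniformly on compact subsets of $[0,\beta_c)$. Both parts of the theorem come from this contrast.

\begin{proof}[Proof of Theorem \ref{thm:transition}(1)]
Suppose that for infinitely many $L$, neither $Z_L$ nor $Z_{2L}$ vanishes in the disc $\{|z-\beta_c|<\delta\}$. For these $L$, both logarithms extend analytically to the disc. Their real parts are at most $CL^4$ there, and their absolute values at $\beta_c$ are at most $CL^4$. The Borel--Carath\'eodory inequality shows that $|\Delta_L|\leq C'L^4$ on the disc $\mathbb D$ of radius $\delta/2$ about $\beta_c$.

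On the segment $J=[\beta_c-\delta/4,\beta_c-\delta/8]$ we have $|\Delta_L|\leq Ce^{-cL}$. Let $\nu>0$ be the harmonic measure of $J$ in $\mathbb D\setminus J$, seen from $\beta_c$. Since $\log|\Delta_L|$ is subharmonic,
$$ |\Delta_L(\beta_c)|\leq(Ce^{-cL})^\nu(C'L^4)^{1-\nu}. $$
The right side tends to zero, which contradicts \eqref{eq:critical}.
\end{proof}

For the second part, we show that $P_i(L)$ can vary with $\beta$ only if distant layers are correlated.

\begin{lem} \label{lem:derivative}
Let $n$ be the odd member of $\{L/2-1,L/2\}$. Then
$$ \bigl(\partial_\beta P_i(L)\bigr)^2\leq4L^2\Cov(H_0,H_n), $$
where the covariance is taken on the torus of shape $\mathbf L^{i-1}$, with layers in direction $i$.
\end{lem}

\begin{proof}
Let $K$ be the transfer operator in direction $i$, and put $Z=\Tr K^L$, so that $P_i(L)=\Tr K^{2L}/Z^2$. Define $B=-\partial_\beta K-\E[H_0]K$. This is the symmetric kernel obtained by inserting $H_0-\E[H_0]$ in the integral that defines $K$. We have $\partial_\beta\log Z=-L\,\E[H_0]$, and therefore
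$$ \partial_\beta P_i(L)=-\frac{2L}{Z^2}\Tr(K^{2L-1}B)=-\frac{2L}{Z^2}\sum_j\lambda_j^{2L-1}B_{jj}, $$
where $B_{jk}$ are the entries of $B$ in a real orthonormal eigenbasis of $K$. The exponents $n-1$ and $L-n-1$ are both even, so
$$ Z\Cov(H_0,H_n)=\Tr(BK^{n-1}BK^{L-n-1})=\sum_{j,k}B_{jk}^2\lambda_k^{n-1}\lambda_j^{L-n-1}\geq\sum_jB_{jj}^2\lambda_j^{L-2}. $$
By the Cauchy--Schwarz inequality,
$$ \Bigl(\sum_j\lambda_j^{2L-1}B_{jj}\Bigr)^2\leq\sum_jB_{jj}^2\lambda_j^{L-2}\cdot\sum_j\lambda_j^{3L}\leq Z\Cov(H_0,H_n)\cdot Z^3 . \qedhere $$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:transition}(2)]
By \eqref{eq:critical} and \eqref{eq:telescope}, for each $L$ there is an $i$ such that $P_i(L)\leq1-2^{-25}$ at $\beta_c$. At $\beta_c-\delta$ we have $-\log P_i(L)\leq16\Delta_L\to0$, so there $P_i(L)\geq1-2^{-26}$ once $L$ is large. The mean value theorem gives $\beta\in(\beta_c-\delta,\beta_c)$ with $|\partial_\beta P_i(L)|\geq2^{-26}/\delta$. At this $\beta$, Lemma \ref{lem:derivative} shows that
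$$ \Cov(H_0,H_n)\geq2^{-54}\delta^{-2}L^{-2}. $$
Each of $H_0$ and $H_n$ is a combination of the variables $S(U_p)$ with non-negative coefficients, whose sum is $6|\mathbf L^{i-1}|/L\leq48L^3$. Hence some $p$ in layer $0$ and $q$ in layer $n$ satisfy
$$ \Cov(\Tr U_p,\Tr U_q)=\Cov(S(U_p),S(U_q))\geq 2^{-54}\,48^{-2}\,\delta^{-2}L^{-8}. $$
These plaquettes are at distance at least $L/2-2$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:boundary}}

Let $k=\lfloor r/4\rfloor$, and let $A_r$ be the event that $[-r,r]^4$ contains a bad path of length $k$. We take both boundary conditions from the torus of side $L=8r$.

In the ordinary model, Proposition \ref{prop:peierls} shows that $A_r$ has probability at most $(2r)^4(8\eta)^k\leq(2r)^42^{-k}$. Conditioning on the edges on and outside the boundary of $[-2r,2r]^4$, we find a boundary condition under which the same bound holds.

In the twisted model there is always a bad path of length $L$. Its first cell is based within distance $r/2$ of one of the $2^{12}$ points $z\in\T_L$ whose coordinates are multiples of $r$. Its first $k$ cells then lie in $z+[-r,r]^4$. So for some $z$, this box contains a bad path of length $k$ with probability at least $2^{-12}$. Condition on the edges on and outside the boundary of $z+[-2r,2r]^4$. By Lemma \ref{lem:local}, a change of variables that preserves badness turns the conditional law into the ordinary model in that box, with some boundary condition. Thus there is a boundary condition under which $A_r$ has probability at least $2^{-12}$. For large $r$ the two probabilities differ by at least $2^{-13}$. \qed

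\appendix

\section{The Pin group and the Bianchi identity}

We recall here the standard description of the double cover of $O(N)$; see \cite[Chapter I]{LM} for details. The real Clifford algebra has generators $\gamma_1,\ldots,\gamma_N$, with $\gamma_a^2=1$ and $\gamma_a\gamma_b=-\gamma_b\gamma_a$ for $a\neq b$. Identify $v\in\R^N$ with $\sum_av_a\gamma_a$. The compact group $\Pin(N)$ consists of all products of unit vectors. There is a continuous surjective homomorphism $\pi:\Pin(N)\to O(N)$, with kernel $\{\pm1\}$, that sends each unit vector $v$ to the reflection in $v^\perp$.

The element $\Gamma=\gamma_1\cdots\gamma_N$ satisfies $\pi(\Gamma)=-I$. Because $N$ is even, it anticommutes with every $\gamma_a$. Therefore
\begin{equation} \label{eq:Gamma}
u\,\Gamma u^{-1}=\det\pi(u)\,\Gamma\qquad\text{for all }u\in\Pin(N).
\end{equation}
So although $-I$ commutes with $\kappa$, their lifts anticommute. This sign is what forces the monopole line.

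Give the Clifford algebra the Euclidean norm in which the monomials $\gamma_{a_1}\cdots\gamma_{a_l}$, with $a_1<\cdots<a_l$, are orthonormal. Left or right multiplication by a unit vector is a symmetric involution, and hence an isometry. We use this norm to measure distances in $\Pin(N)$.

\begin{lem} \label{lem:small}
There is $\eps_0=\eps_0(N)>0$ with the following property. Suppose that $g_1,\ldots,g_6\in G$ satisfy $S(g_l)\leq\eps_0$, and let $s_l$ be a lift of $g_l$ that is as near as possible to $1$. Then $\prod_{l=1}^6v_ls_l^{\pm1}v_l^{-1}\neq-1$ for all $v_1,\ldots,v_6\in\Pin(N)$ and all choices of signs.
\end{lem}

\begin{proof}
The elements of $\pi^{-1}(G)$ at distance at least $1/3$ from both $1$ and $-1$ form a compact set, on which $S\circ\pi$ is positive. Take $\eps_0$ smaller than its minimum there. Then $|s_l-1|<1/3$ for each $l$. Inversion and conjugation preserve the distance to $1$, and $|uv-1|\leq|u-1|+|v-1|$. So the product is at distance less than $2$ from $1$, and cannot equal $-1$.
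\end{proof}

Finally, let $\tilde U$ be a configuration with values in any group, and consider a cube $(x;i,j,k)$ with $i<j<k$. Write $u_l=\tilde U_{x,x+e_l}$. The lattice Bianchi identity is
\begin{multline} \label{eq:bianchi}
\tilde U_{(x;i,j)}\cdot u_j\tilde U_{(x+e_j;i,k)}u_j^{-1}\cdot\tilde U_{(x;j,k)}\\
\cdot u_k\tilde U_{(x+e_k;i,j)}^{-1}u_k^{-1}\cdot\tilde U_{(x;i,k)}^{-1}\cdot u_i\tilde U_{(x+e_i;j,k)}^{-1}u_i^{-1}=1 .
\end{multline}
To check it, let $[ijk]$ be the product of $\tilde U$ along the path from $x$ that steps in directions $i$, $j$, $k$ in this order. The six factors in \eqref{eq:bianchi} are the ratios $ab^{-1}$ of consecutive terms $a,b$ of the sequence
$$ [ijk],\ [jik],\ [jki],\ [kji],\ [kij],\ [ikj],\ [ijk], $$
so their product telescopes.

\end{document}
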